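\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tTheta}{\widetilde{\Theta}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\Partner}{\textsc{Partner}}

\title{\textbf{On the Strong Probe Complexity of Maximal Matching}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
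A local computation algorithm (LCA) answers queries about a solution to a graph problem while reading only a small part of the graph. A \emph{strong probe} names a vertex and returns all of its neighbors. Feige, Patt-Shamir and Vardi showed that an LCA for maximal matching on $n$-vertex graphs needs $n^{1/2-o(1)}$ strong probes. Trivially, $n$ probes suffice.

We show that for randomized LCAs that succeed with high probability the correct exponent is $2/3$: $\Omega(n^{2/3}/\log^{10}n)$ strong probes are necessary, and $n^{2/3}\log^{O(1)}n$ are sufficient. More generally, for every bound $\Delta$ on the degrees, the strong probe complexity of maximal matching is $\min\{\Delta^2,n^{2/3}\}$ up to factors polylogarithmic in $n$.

The earlier lower bound was derived from one for approximate vertex cover. We show that the vertex cover bound is tight up to polylogarithmic factors. Hence maximal matching is polynomially harder than approximating vertex cover within a factor of $2+o(1)$.
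\end{abstract}

\section{Introduction}

When a graph is too large to read, one may still need small pieces of a solution to a problem on it. A \emph{local computation algorithm} (LCA), introduced by Rubinfeld et al.~\cite{RTVX11} and Alon et al.~\cite{ARVX12}, supplies such pieces on demand. An LCA for maximal matching, for example, is given an edge and decides whether it is matched, or is given a vertex and names its partner. Different queries share nothing but a random seed, and yet all of the answers must describe the same maximal matching. The cost of an LCA is the largest number of probes to the graph that it makes for one query.

Feige, Patt-Shamir and Vardi~\cite{FPV} studied LCAs on graphs of unbounded degree, where it matters what a probe returns. A \textbf{weak probe} returns one neighbor of a vertex, and a \textbf{strong probe (SP)} returns all of them. Their main result on strong probes is that approximating the minimum vertex cover within a factor of $\frac12n^{1-2\eps}$ requires $\eps n^{\eps}$ probes, and therefore maximal matching requires $n^{1/2-o(1)}$ probes. With $n$ strong probes one reads the whole graph. To our knowledge, neither bound for maximal matching has been improved, and it was not known whether $o(n)$ strong probes suffice. In this work we close the gap up to polylogarithmic factors.

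\subsection{Our Contributions}

The notations $\tO$ and $\tTheta$ hide factors polylogarithmic in $n$. In Section~\ref{sec:lower} we raise the exponent in the lower bound from $1/2$ to $2/3$.

\begin{theorem}\label{thm:lower}
Every SP LCA for maximal matching with failure probability at most $1/n$ requires $\Omega(n^{2/3}/\log^{10}n)$ probes, even for edge queries in bipartite graphs. If the degrees are promised to be at most $\Delta$, it requires $\Omega(D^2/\log^{10}D)$ probes, where $D=\lfloor\min\{\Delta,n^{1/3}\}\rfloor$.
\end{theorem}

In Sections~\ref{sec:bounded} and~\ref{sec:high} we give matching upper bounds. Both algorithms answer vertex queries, and their failure probability is $n^{-c}$ for any desired constant $c$.

\begin{theorem}\label{thm:bounded}
There is an SP LCA for maximal matching in graphs of maximum degree at most $\Delta$ that uses $\tO(\Delta^2)$ probes.
\end{theorem}

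\begin{theorem}\label{thm:upper}
There is an SP LCA for maximal matching in arbitrary graphs that uses $\tO(n^{2/3})$ probes.
\end{theorem}

Thus the strong probe complexity of maximal matching is $\tTheta(\min\{\Delta^2,n^{2/3}\})$, for every $\Delta$ and for both types of query.

These theorems use the common convention that an LCA may err with small probability. The definition in~\cite{FPV} is stricter: the answers must be correct for every seed, and only the probe bound may fail. We call such an LCA \emph{zero-error}. For zero-error LCAs the type of query matters.

\begin{proposition}\label{prop:zero}
For zero-error SP LCAs with failure probability $1/n$, the probe complexity of maximal matching is $\tTheta(n^{2/3})$ for edge queries and $\Theta(n)$ for vertex queries.
\end{proposition}

Finally, in Section~\ref{sec:VC} we show that the vertex cover bound of~\cite{FPV} cannot be improved by more than a polylogarithmic factor. In particular, Theorem~\ref{thm:lower} cannot be proved by way of $O(1)$-approximate vertex cover.

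\begin{theorem}\label{thm:VC}
For every $1\le\alpha\le n$, there is an SP LCA that uses $\tO(\sqrt{n/\alpha})$ probes and always computes a vertex cover, whose expected size is $O(\alpha)$ times the minimum. For $\alpha=1$ the ratio is $2+o(1)$.
\end{theorem}

\subsection{Overview of our Techniques}

In Section~\ref{sec:lower} we use random bipartite graphs with about $D^3$ vertices and degrees about $D$. In such a graph every maximal matching covers all but roughly a $1/D$ fraction of the smaller side, where isolated vertices are not counted. A parameter $\theta$ controls the number of isolated vertices on one side, so the size of the matching, as a function of $\theta$, has a corner where the sides are equal. We hide $\theta$ so well that $q$ strong probes reveal no more about it than $2q$ tosses of a coin with bias $\theta$. The expected output size of the LCA is then smooth at scale $1/\sqrt q$, and it can follow the corner only if $q$ is nearly $D^2$.

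In Section~\ref{sec:bounded} we analyze the recursive simulation of the randomized greedy algorithm from the \emph{worst} starting vertex. We first expose only which edges are matched, and when. Given this information, the recursion is dominated by a branching process. Its mean size satisfies a linear recurrence with random coefficients, which we control by a cubic potential function. The greedy algorithm is stopped when the remaining degrees are polylogarithmic, and the LCA of Ghaffari~\cite{Gha22} completes the matching.

In Section~\ref{sec:high} we reduce the maximum degree to $D$ with $\tO(n/D)$ probes. These probes are the same for all queries, and they determine exactly which vertices are removed. Consequently the costs of the two stages add rather than multiply, and $D=n^{1/3}$ balances them. The difficulty is to name a large vertex set that has a perfect matching without seeing most of its edges. We learn the adjacency matrix up to a small spectral error, and use it to split the graph into expanders. A small balanced random subset of a bipartite expander, sampled in proportion to the degrees, has a perfect matching. That matching needs to be found only when a vertex of the subset is queried.

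\subsection{Related Work}

The recursive simulation of greedy matching is due to Nguyen and Onak~\cite{NO08}. Yoshida, Yamamoto and Ito~\cite{YYI12} and Behnezhad~\cite{Beh21} bound its cost from a \emph{random} starting point, and we use the version in~\cite{Beh21}. Kapralov et al.~\cite{KMNT20} show that the simulation can take $\Delta^{2-\eps}$ steps in expectation from a worst-case starting point. That is a lower bound for one algorithm, whereas Theorem~\ref{thm:lower} applies to all LCAs. Dalirrooyfard et al.~\cite{DMMR26} prove a $\poly(\Delta)$ bound for greedy independent set from every vertex of a tree. Ghaffari~\cite{Gha22} gives a different LCA, with $\poly(\Delta)\log n$ weak probes, for maximal independent set and hence for maximal matching; the exponent of $\Delta$ is a large constant. Behnezhad, Roghani and Rubinstein~\cite{BRR23} prove a $\Delta^{\Omega(1/\eps)}$ lower bound for nearly maximum matchings, which does not apply to maximal ones. T\v{e}tek and Thorup~\cite{TT22} study strong probes, under the name of full neighborhood access, for sampling and counting problems.

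Several of our tools have a history. Hiding the size of a support by matching moments is standard in distribution testing~\cite{RRSS09}. The distributions in Claim~\ref{clm:labels} are an instance of bounded indistinguishability~\cite{BIVW16}, and the use of perfect squares in them follows the dual polynomials for OR (see~\cite{Spa08}). Expander decompositions are classical~\cite{KVV04}; our way of computing one from noisy estimates resembles localization in private optimization~\cite{FKT20}. Norms of random submatrices are studied in~\cite{RV07,Tro15}, and random vertex subsets of expanders are shown to expand in~\cite{AKY22,FHMV24}.

\section{Preliminaries}

The input is a simple graph $G=(V,E)$ with $V=[n]$, and $n$ is assumed to be large. We write $N(v)$ for the neighborhood of $v$, and $e(S,T)$ for the number of edges between disjoint sets $S$ and $T$. The symbol $\log$ denotes the base $2$ logarithm, and $\|\cdot\|$ is the Euclidean norm of a vector or the spectral norm of a matrix.

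\begin{definition}[Probes and queries]
A \emph{strong probe} to $v\in V$ returns the list of neighbors of $v$. For a matching problem, an \emph{edge query} asks whether a given edge of $G$ is matched. A \emph{vertex query} asks for the partner of a given vertex, if it has one.
\end{definition}

\begin{definition}[LCA]
An SP LCA knows $n$ and the degree bound, if there is one. It answers each query separately, using strong probes and a random seed common to all queries. It \emph{uses $q$ probes with failure probability $\delta$} if for every input, with probability at least $1-\delta$ over the seed, every query takes at most $q$ probes and the answers together form a feasible solution. It is \emph{zero-error} if the answers form a feasible solution for every input and every seed.
\end{definition}

As in~\cite{FPV}, we do not restrict the running time or the seed length. We treat seeds as real numbers when convenient; finite precision changes the probabilities negligibly. Unless an LCA has to be zero-error, we may stop it after $q$ probes. An LCA for vertex queries also answers edge queries.

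Throughout, $L=\lceil\ln^2n\rceil$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $\poly(n)e^{-\Omega(L)}$. We freely take union bounds over polynomially many such events. We use two known results on LCAs.

\begin{theorem}[\cite{Gha22}]\label{thm:ghaffari}
For every constant $c$, there is an LCA that answers vertex queries to a maximal matching in graphs of maximum degree at most $\Delta$, and uses $\poly(\Delta)\log n$ probes with failure probability $n^{-c}$.
\end{theorem}

\begin{theorem}[\cite{Beh21}]\label{thm:behnezhad}
Order the $m$ edges of an $n$-vertex graph uniformly at random. There is a recursive procedure that decides whether a vertex is covered by the greedy matching for this order. Each recursive call crosses one edge and inspects the list of edges at its far endpoint. The expected number of recursive calls, summed over all starting vertices, is $O(m\log n)$.
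\end{theorem}

\section{Lower Bound for Maximal Matching}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. The first statement is the case $\Delta=n$ of the second. We may assume that $D$ exceeds a large constant. Let $\mcA$ be an LCA for edge queries with failure probability at most $1/n$ that never makes more than $q-1$ probes. We may also assume that $q\le D^2$.

\subsection{The Graphs}

Set
\[
K=\lceil7\ln D\rceil,\qquad m=K^2,\qquad \gamma=4^{-K}\binom{2K}{K},
\]
so that $1/(2\sqrt K)\le\gamma\le1/4$. Let $Z+K$ have the binomial distribution with parameters $2K$ and $1/2$. For a function $g$ on the integers, $\E[(-1)^Zg(Z)]$ is, up to sign, $4^{-K}$ times the $2K$th central difference of $g$ at $0$. Hence
\begin{equation}\label{eq:poly}
\E[(-1)^Zg(Z)]=0\quad\text{for every polynomial $g$ of degree less than $2K$.}
\end{equation}
The second central difference of $\max\{z,0\}$ is the indicator of $z=0$, and so
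\begin{equation}\label{eq:corner}
\bigl|\E[(-1)^Z\max\{Z,0\}]\bigr|=4^{-K}\binom{2K-2}{K-1}\ge\frac\gamma4.
\end{equation}

\begin{claim}\label{clm:labels}
There are distributions $\mu_+$ and $\mu_-$ on sets $S\subseteq[m]$ such that $\mu_+(\emptyset)=2\gamma$, $\mu_-(\emptyset)=0$, and for every $J\subseteq[m]$ with $|J|<K$, the set $S\cap J$ has the same distribution under both.
\end{claim}

\begin{proof}
Let $S$ be a uniformly random subset of $[m]$ of size $Z^2$, and let $\mu_\pm$ be its distribution conditioned on $(-1)^Z=\pm1$. Both conditions have probability $1/2$, which gives the probabilities of $\emptyset$. For $T\subseteq J$, in terms of falling factorials,
\[
\Pr[S\cap J=T\mid Z]=\frac{(Z^2)_{|T|}\,(m-Z^2)_{|J\setminus T|}}{(m)_{|J|}}.
\]
This is a polynomial in $Z$ of degree $2|J|<2K$, so~\eqref{eq:poly} applies.
\end{proof}

Fix disjoint vertex sets $U$ and $W$, with $|U|=N=\lfloor D^3/2\rfloor$ and $|W|=\lceil(1-\gamma)N\rceil\ge D^3/3$. All other vertices will be isolated. Each $u\in U$ is given $m$ nonempty sets $B_{u,1},\dots,B_{u,m}\subseteq W$, called its \emph{bundles}. The \emph{host graph} joins $u$ to all vertices of its bundles.

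\begin{lemma}\label{lem:host}
The bundles can be chosen so that the following hold, for some $s=O(K^3N/D)$.
\begin{enumerate}
\item The host graph has at most $ND/4$ edges and maximum degree at most $D$.
\item For every $Q\subseteq W$ with $|Q|\le q$, fewer than $q$ vertices of $U$ have $K$ or more bundles that meet $Q$.
\item The union of any $s$ bundles of distinct vertices misses fewer than $s$ vertices of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=\lfloor D/(4m)\rfloor$, and form each bundle from $b$ independent uniform samples of $W$. Degrees in $U$ are at most $D/4$. Each vertex of $W$ is sampled at most $D/3$ times in expectation, so Item~1 holds with probability $1-o(1)$ by the Chernoff bound.

For fixed $u$ and $Q$ with $|Q|=q$, the probability that at least $K$ samples of $u$ lie in $Q$ is at most
\[
\binom{mb}{K}\Bigl(\frac q{|W|}\Bigr)^K\le\Bigl(\frac{3e}{4K}\Bigr)^K\le D^{-7}.
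\]
Therefore Item~2 fails with probability at most $(|W|ND^{-7})^q=o(1)$.

Let $s=\lceil7|W|(\ln D)/b\rceil$. Given $s$ bundles and $s$ vertices of $W$, the bundles miss all of these vertices with probability at most $\exp(-bs^2/|W|)\le D^{-7s}$. Therefore Item~3 fails with probability at most $(Nm|W|D^{-7})^s=o(1)$.
\end{proof}

Fix such bundles. For $\theta\in[-1,1]$ we define a random subgraph $G_\theta$ of the host graph. Independently for each $u\in U$, draw a sign $\chi_u\in\{\pm1\}$ with mean $\theta$, draw a \emph{label} $S_u$ from $\mu_{\chi_u}$, and join $u$ to $\bigcup_{j\in S_u}B_{u,j}$. Neighbors are listed in increasing order. Let
\[
F(\theta)=\frac1N\,\E\bigl[\text{number of edges of $G_\theta$ on which $\mcA$ answers ``yes''}\bigr],
\]
where the expectation is over the graph and the seed.

\subsection{The Size of the Output}

We show that correctness forces $F$ to have a corner, while the probe bound forces it to be smooth.

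\begin{lemma}\label{lem:corner}
For all $\theta\in[-1,1]$, we have $F(\theta)=1-\gamma-\gamma\max\{\theta,0\}\pm O(K^3/D)$.
\end{lemma}

\begin{proof}
Let $Y$ be the number of vertices of $U$ with a nonempty label. It is binomial with mean $(1-\gamma-\gamma\theta)N$, so $\E|Y-\E Y|\le\sqrt N$. By Item~3 of Lemma~\ref{lem:host}, a maximal matching cannot leave unmatched both $s$ of these vertices and $s$ vertices of $W$. Its size is therefore within $s$ of $\min\{Y,|W|\}$. The event that $\mcA$ fails changes $F$ by $O(D/n)=O(1/D)$, by Item~1. Finally, $\min\{\E Y,|W|\}$ is within $1$ of $(1-\gamma-\gamma\max\{\theta,0\})N$.
\end{proof}

\begin{lemma}\label{lem:smooth}
$F$ is a polynomial, and $|F(\theta)|\le D$ for every complex $\theta$ with $|\theta|\le1/\sqrt q$.
\end{lemma}

\begin{proof}
Fix an edge $e$ of the host graph. Consider the procedure that probes an endpoint of $e$, rejects if $e$ is absent from $G_\theta$, and otherwise returns the answer of $\mcA$ on $e$. It makes at most $q$ probes. Let $p_e(\theta)$ be its acceptance probability, so that $F=\frac1N\sum_ep_e$.

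View each label as a string of $m$ bits. A probe to $u\in U$ can be answered by reading all bits of $S_u$. A probe to $w\in W$ can be answered by reading bit $j$ of $S_u$ for all pairs $(u,j)$ with $w\in B_{u,j}$. We generate these bits one at a time, when they are first needed, each from its distribution conditioned on $\chi_u$ and on the bits of $S_u$ generated earlier. By Claim~\ref{clm:labels}, the first $K-1$ bits requested from $S_u$ can be generated without looking at $\chi_u$. So $\chi_u$ is needed only if $u$ is probed, or if $K$ bundles of $u$ contain probed vertices. By Item~2 of Lemma~\ref{lem:host}, at most $2q$ signs are ever needed.

The signs are independent and identically distributed, so we may supply them, in the order in which they are needed, from a list of $2q$ independent signs with mean $\theta$. Nothing else in the simulation depends on $\theta$. Thus there are numbers $g(y)\in[0,1]$ such that
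\[
p_e(\theta)=\sum_{y\in\{\pm1\}^{2q}}g(y)\prod_{i=1}^{2q}\frac{1+\theta y_i}2 .
\]
For complex $\theta$ with $|\theta|\le1/\sqrt q$, this gives
\[
|p_e(\theta)|\le\Bigl(\frac{|1+\theta|+|1-\theta|}2\Bigr)^{2q}\le(1+|\theta|^2)^q<4.
\]
The host graph has at most $ND/4$ edges, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $h=1/(2K\sqrt q)$, so that $|hZ|\le1/(2\sqrt q)$. We estimate $X=|\E[(-1)^ZF(hZ)]|$ in two ways. By Lemma~\ref{lem:smooth} and Cauchy's estimate, the coefficient of $\theta^j$ in $F$ is at most $Dq^{j/2}$ in absolute value. The terms with $j<2K$ do not contribute to $X$, by~\eqref{eq:poly}. Hence
\[
X\le D\sum_{j\ge2K}2^{-j}\le\frac1D.
\]
On the other hand, Lemma~\ref{lem:corner}, \eqref{eq:poly} and~\eqref{eq:corner} give
\[
X\ge\frac{\gamma^2h}4-O\Bigl(\frac{K^3}D\Bigr)\ge\frac1{32K^2\sqrt q}-O\Bigl(\frac{K^3}D\Bigr).
\]
Together these imply $q=\Omega(D^2/K^{10})$.
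\end{proof}

\section{Maximal Matching in Bounded Degree Graphs}\label{sec:bounded}

In this section we prove Theorem~\ref{thm:bounded}. Increasing the degree bound if necessary, we assume that $L^{20}\le\Delta\le n$. Set
\[
\sigma=1/L,\qquad t_0=\sigma^2/\Delta,\qquad t_1=L^{-15}.
\]

The seed assigns to each edge $e$ an independent exponential time $T_e$ of mean $1$. At time $T_e$, the edge joins the matching if it is \emph{available}, meaning that both of its endpoints are still \emph{free} (unmatched). We stop at time $t_1$. The following procedure returns the partner of $v$ if $v$ is matched before time $t$, and ``free'' otherwise. Its correctness follows by induction on the number of edges with $T_e<t$.

\begin{quote}
$\Partner(v,t)$: Probe $v$, unless it has already been probed. Go over the neighbors $u$ with $T_{uv}<t$ in increasing order of $T_{uv}$, and return the first $u$ for which $\Partner(u,T_{uv})$ returns ``free''. If there is none, return ``free''.
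\end{quote}

\subsection{The Greedy Process}

The \emph{history} up to time $t$ consists of the edges matched by time $t$, together with their times. With respect to the history, each available edge joins the matching at rate $1$. Let $I_v(t)$ indicate that $v$ is free at time $t$. For every vertex $v$, free or not, define
\[
\lambda_v(t)=\sum_{u\in N(v)}I_u(t),\qquad
\phi_v(t)=\int_0^t\lambda_v(s)\sqrt s\,ds,\qquad
\psi_v(t)=\frac{\phi_v(t)}{\sqrt t},
\]
with $\psi_v(0)=0$. As $\lambda_v$ is nonincreasing,
\begin{equation}\label{eq:mono}
\lambda_v(t)\le\frac{3\psi_v(t)}{2t}.
\end{equation}

\begin{claim}\label{clm:hazard}
W.o.p., whenever $v$ is free at all times before $t$, we have $\psi_v(t)\le L$ and $t\lambda_v(t)\le L$.
\end{claim}

\begin{proof}
Both quantities are at most $\Lambda_v(t)=\int_0^t\lambda_v(s)\,ds$. A free vertex $v$ is matched at rate $\lambda_v$, so $I_ve^{\Lambda_v}$ is a nonnegative martingale with initial value $1$. It reaches $e^L$ with probability at most $e^{-L}$.
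\end{proof}

We need a Chernoff bound for this process. Suppose that each edge has a weight $w_e(t)\ge0$ that is predictable, that is, determined by the history before time $t$. Let
\[
J(t)=\sum_{e\text{ matched by time }t}w_e(T_e),\qquad
\bar J(t)=\int_0^t\sum_{e\text{ available at time }s}w_e(s)\,ds .
\]
We say that \emph{$b$ bounds the weights up to time $t$} if $w_e(s)\le b$ whenever $s\le t$ and $e$ is available just before $s$. The next lemma is standard, and is proved in Appendix~\ref{app:conc}.

\begin{lemma}\label{lem:chernoff}
Let $0<\eta\le1$. W.o.p., for every $t$ and every $b\in[n^{-10},n^{10}]$ that bounds the weights up to time $t$, we have $|J(t)-\bar J(t)|\le\eta\bar J(t)+2bL/\eta$.
\end{lemma}

The following inequality is the source of the exponent $2$ in Theorem~\ref{thm:bounded}.

\begin{lemma}\label{lem:cubic}
W.o.p., for every $v$ and every $t\in[t_0,t_1]$,
\[
\sum_{u\in N(v)}I_u(t)\psi_u(t)\le\lambda_v(t)+(1+\sigma)\frac{\psi_v(t)}{2t}+\frac{\sigma^2}t .
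\]
\end{lemma}

\begin{proof}
Fix $v$, and consider the potential
\[
Y(t)=\sum_{u\in N(v)}I_u(t)\bigl(\phi_u(t)^3+4t^{3/2}\bigr).
\]
When an edge $e$ is matched, $Y$ drops by $w_e(t)=\sum_{u\in e\cap N(v)}(\phi_u(t)^3+4t^{3/2})$. For these weights,
\[
\bar J'(t)=\sum_{u\in N(v)}I_u\lambda_u\bigl(\phi_u^3+4t^{3/2}\bigr).
\]
For $x,y\ge0$ we have $x^3-3x^2y+4y^3=(x-2y)^2(x+y)\ge0$. Hence, between jumps,
\[
Y'(t)=\sum_{u\in N(v)}I_u\bigl(3\phi_u^2\sqrt t\,\lambda_u+6\sqrt t\bigr)\le\bar J'(t)+6\phi_v'(t).
\]
As $Y(0)=0$, it follows that $Y(t)\le6\phi_v(t)+\bar J(t)-J(t)$.

By Claim~\ref{clm:hazard}, $b=3L^3t^{3/2}$ bounds the weights up to time $t$. The same claim gives
\[
\bar J'(t)\le(L^3+4)\sqrt t\sum_{u\in N(v)}I_u\cdot t\lambda_u\le2L^4\phi_v'(t),
\]
so $\bar J(t)\le2L^4\phi_v(t)$. Lemma~\ref{lem:chernoff} with $\eta=1/(2L^5)$ now yields
\[
Y(t)\le(6+\sigma)\phi_v(t)+12L^9t^{3/2}\le(6+\sigma)\phi_v(t)+\sigma^2\sqrt t .
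\]
Finally, $x^3-12x+16=(x-2)^2(x+4)\ge0$ for $x\ge0$, and therefore
\[
\sum_{u\in N(v)}I_u\psi_u\le\sum_{u\in N(v)}I_u\Bigl(1+\frac{\psi_u^3+4}{12}\Bigr)=\lambda_v+\frac{Y(t)}{12t^{3/2}}.
\]
Substituting the bound on $Y(t)$ proves the lemma.
\end{proof}

\subsection{The Number of Probes}

We assign to each vertex a \emph{cost} $c_v(t)$ that depends only on the history. Initially $c_v(0)=1$. While $v$ is free,
\[
c_v'(t)=(1+\sigma)\sum_{u\in N(v)}(1-I_u(t))\,c_u(t).
\]
When an edge $uv$ is matched, both $c_u$ and $c_v$ are replaced by $c_u+c_v$, and they do not change afterwards. Let $R_v(t)=\sum_{u\in N(v)}c_u(t)$. We first bound the costs, and then show that they control the number of probes.

\begin{lemma}\label{lem:cost}
Let $c^*=\Delta^2/L^{10}$. W.o.p., $c_v(t_1)\le c^*$ for every $v$, and $R_v(t_1)\le4c^*$ for every $v$ that is free at time $t_1$.
\end{lemma}

\begin{proof}
Fix $v$. When an edge $uu'$ is matched, $R_v$ increases by
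\[
w_{uu'}=\one[u\in N(v)]\,c_{u'}+\one[u'\in N(v)]\,c_u,
\]
where the costs are taken just before the jump. For these weights, $\bar J'=\sum_{u\in N(v)}I_u\sum_{u'\in N(u)}I_{u'}c_{u'}$. Between jumps, $R_v'=(1+\sigma)\sum_{u\in N(v)}I_u\sum_{u'\in N(u)}(1-I_{u'})c_{u'}$. By Lemma~\ref{lem:chernoff} with $\eta=\sigma$, w.o.p.
\begin{equation}\label{eq:rec}
R_v(t)\le\Delta+2bL^2+(1+\sigma)\int_0^t\sum_{u\in N(v)}I_u(s)R_u(s)\,ds
\end{equation}
for all $v$ and $t$, and all $b\in[n^{-10},n^{10}]$ that bound the weights up to time $t$. Assume that~\eqref{eq:rec} and the conclusions of Claim~\ref{clm:hazard} and Lemma~\ref{lem:cubic} hold. The rest of the proof is deterministic.

Let $f(t)=\Delta L^2\max\{1,t/t_0\}^{1+6\sigma}$. We claim that
\begin{equation}\label{eq:inv}
R_v(t)<f(t)\bigl(\psi_v(t)+\sigma\bigr)\qquad\text{for all $v$ and all $t\le t_1$.}
\end{equation}
Otherwise, by right-continuity, there is a first time $t$ at which~\eqref{eq:inv} fails, say for $v$. At every time before $t$, each free vertex has cost at most $1+(1+\sigma)tf(t)(L+\sigma)$. So we may take $b=2+4Ltf(t)$ in~\eqref{eq:rec}, and then $\Delta+2bL^2\le2\sigma^2f(t)$.

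For $s<\min\{t,t_0\}$ we have $\psi_u(s)\le\Delta t_0=\sigma^2$, and hence $R_u(s)\le2\sigma f(t)$. These times contribute at most $4\sigma\Delta t_0f(t)\le\sigma^2f(t)$ to the right-hand side of~\eqref{eq:rec}.

For $t_0<s<t$ we use~\eqref{eq:inv}, Lemma~\ref{lem:cubic} and then~\eqref{eq:mono}:
\begin{align*}
(1+\sigma)\sum_{u\in N(v)}I_uR_u
&\le f(s)\Bigl[(1+3\sigma)\Bigl(\lambda_v+\frac{\psi_v}{2s}\Bigr)+\frac{2\sigma^2}s\Bigr]\\
&\le f(s)\Bigl[\lambda_v+\Bigl(\frac12+6\sigma\Bigr)\frac{\psi_v}s+\frac{2\sigma^2}s\Bigr]
\le(f\psi_v)'(s)+2\sigma^2f'(s).
\end{align*}
The last step holds because $\psi_v'=\lambda_v-\psi_v/(2s)$ and $f'=(1+6\sigma)f/s$. Adding the three contributions gives $R_v(t)\le f(t)(\psi_v(t)+5\sigma^2)$, contrary to the choice of $t$. This proves~\eqref{eq:inv}.

Since $t_1/t_0=\Delta/L^{13}\le n$ and $n^{6\sigma}\le2$, we have $f(t_1)\le2\Delta^2/L^{11}$. Thus $R_v(t_1)\le(L+\sigma)f(t_1)\le4c^*$ for free $v$. As above, every cost is at most $2+4Lt_1f(t_1)\le c^*$.
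\end{proof}

Let $G'$ be the graph on $V$ formed by the edges that are available at time $t_1$.

\begin{lemma}\label{lem:simulate}
W.o.p., for every $v$, at most $\Delta^2$ probes to $G$ suffice to compute $\Partner(v,t_1)$ and the neighbors of $v$ in $G'$.
\end{lemma}

\begin{proof}
Condition on a history up to time $t_1$ that satisfies Lemma~\ref{lem:cost}. Let $\tau_v$ be the time at which $v$ is matched, with $\tau_v=t_1$ if it stays free. This history occurs exactly when the matched edges have the prescribed times and every other edge $uv$ has $T_{uv}>\min\{\tau_u,\tau_v\}$. So for the unmatched edges, the differences $T_{uv}-\min\{\tau_u,\tau_v\}$ are independent exponential variables of mean $1$.

Draw an arc from $v$ to $u\in N(v)$ if $\tau_u<T_{uv}<\tau_v$. Each edge can give an arc in at most one direction. The arcs are therefore independent, and the arc from $v$ to $u$ has probability at most $p_{vu}=\max\{\tau_v-\tau_u,0\}$. For $t\le t_1$, the procedure $\Partner(v,t)$ calls $u$ only if $T_{uv}\le\tau_v$. In that case either $uv$ is matched or there is an arc from $v$ to $u$.

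A \emph{unit} is the pair of endpoints of a matched edge, or a single vertex that is free at time $t_1$. The vertices of a unit $x$ have a common final cost $c(x)$, and by the definition of the costs,
\begin{equation}\label{eq:unit}
c(x)=|x|+(1+\sigma)\sum_{v\in x}\sum_{u\in N(v)}p_{vu}\,c_u(t_1).
\end{equation}
Start from a set of units fixed by the history, and explore the units reachable from it. Each step processes one discovered unit by exposing the arcs that leave it. Let $\Gamma$ be the number of vertices in processed units, plus the total cost of the units that are discovered but not yet processed. Put $\theta=\sigma/c^*$. Since $e^y-1\le(1+\sigma)y$ for $0\le y\le\sigma$, processing $x$ multiplies $e^{\theta\Gamma}$ by a factor whose conditional expectation is at most
\[
\exp\Bigl(\theta|x|-\theta c(x)+\sum_{v\in x}\sum_{u\in N(v)}p_{vu}\bigl(e^{\theta c_u(t_1)}-1\bigr)\Bigr)\le1,
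\]
by~\eqref{eq:unit}. By Markov's inequality, with probability at least $1-e^{-L}$ the number of vertices reached exceeds the initial value of $\Gamma$ by at most $L/\theta=L^2c^*$.

If $v$ is matched, we only need to run $\Partner(v,t_1)$, and initially $\Gamma\le c^*$. If $v$ is free, we also run $\Partner(u,t_1)$ for all $u\in N(v)$, and initially $\Gamma\le c^*+R_v(t_1)\le5c^*$. In both cases at most $(5+L^2)c^*\le\Delta^2$ vertices are probed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
By Claim~\ref{clm:hazard}, w.o.p.\ $G'$ has maximum degree at most $L/t_1=L^{16}$. On query $v$, return $\Partner(v,t_1)$ if this is a vertex. Otherwise run the LCA of Theorem~\ref{thm:ghaffari} on $G'$ with an independent seed. It makes $\tO(1)$ probes to $G'$, and by Lemma~\ref{lem:simulate} each of them costs at most $\Delta^2$ probes to $G$. The union of the two matchings is maximal in $G$.
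\end{proof}

\section{Maximal Matching in High Degree Graphs}\label{sec:high}

In this section we derive Theorem~\ref{thm:upper} from the following reduction.

\begin{theorem}\label{thm:reduce}
Let $L^{100}\le D\le n$. There is a randomized procedure that makes $\tO(n/D)$ strong probes and outputs disjoint vertex sets, called \emph{blocks}, each of size $\tO(n/D)$. W.o.p., every block induces a graph with a perfect matching, and the vertices outside the blocks induce a graph of maximum degree at most $D$.
\end{theorem}

Every step of the procedure uses fresh randomness. A set is \emph{known} if it is determined by the steps already taken. If a step cannot be carried out, or a bound on the number of probes or on a block size is exceeded, the procedure stops and outputs no blocks. W.o.p.\ this will not happen.

We repeatedly estimate degrees as follows. Given a known set $U$ and parameters $d\ge1$ and $0<\eps\le1$, probe each vertex of $U$ with probability $\min\{1,L/(\eps^2d)\}$. By the Chernoff bound, w.o.p.\ this gives, for \emph{every} $v\in V$, an estimate of $|N(v)\cap U|$ with error at most $\eps\max\{d,|N(v)\cap U|\}$. The matrix analogue of this fact is a standard consequence of the matrix Bernstein inequality; see Appendix~\ref{app:conc}.

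\begin{lemma}\label{lem:matrix}
Let $0<\eta\le1$, and let $M$ be a matrix with at most $2n$ rows and $\|M\|\le4$. Keep each column $M_v$ independently with probability $p_v>0$, where $\|M_v\|^2/p_v\le\eta^2/L$. Then w.o.p.
\[
\Bigl\|\sum_{v\text{ kept}}M_vM_v^{\top}/p_v-MM^{\top}\Bigr\|\le\eta .
\]
\end{lemma}

In the next two subsections, $H$ is the bipartite graph formed by the edges of $G$ between two known disjoint sets. We assume that
\begin{equation}\label{eq:star}
\text{$H$ has $N$ vertices, maximum degree at most $d$, and at least $Nd/L$ edges,}
\end{equation}
where $d\ge L^{60}$ is known. In particular $N/d\ge1/L$. Set $\beta=L^{-2}$ and $\eps=L^{-7}$.

\subsection{Finding Expanders}

\begin{lemma}\label{lem:learn}
Let $H'$ be obtained from $H$ by deleting the edges between different parts of a known partition, and let $A$ be its adjacency matrix. With $\tO(N/d)$ probes one can w.o.p.\ estimate all degrees of $H'$ within $\eps d$, and find a matrix $\hat A$ with $\|A-\hat A\|\le\eps d$.
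\end{lemma}

\begin{proof}
A probe to $H'$ costs one probe to $G$, so the degrees can be estimated as above. Let $X=A/d$. Then $\|X\|\le1$, and the columns of $X$ have squared norm at most $1/d$. Let $\eta=(\eps/3)^4$ and $p=5L/(\eta^2d)\le1$. Probe two independent samples, each containing every vertex of $H$ independently with probability $p$. Let $\Pi_i$ be the diagonal matrix with $1/p$ on the $i$th sample and $0$ elsewhere. The probes determine
\[
X_2=X\Pi_1X\qquad\text{and}\qquad X_3=X_2\Pi_2X.
\]

By Lemma~\ref{lem:matrix}, $\|X_2-X^2\|\le\eta$, and so $\|X\Pi_1^{1/2}\|^2=\|X_2\|\le2$. W.o.p.\ every vertex has at most $2pd$ neighbors in the first sample, so the columns of $\Pi_1^{1/2}X$ have squared norm at most $2/d$. Hence the columns of $X_2$ have squared norm at most $4/d$. Apply Lemma~\ref{lem:matrix}, with the second sample, to the matrix formed by stacking $X_2$ on top of $X$. The off-diagonal block of its conclusion gives $\|X_3-X_2X\|\le\eta$, and so $\|X_3-X^3\|\le2\eta$.

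Choose any symmetric $Y$ with $\|Y\|\le1$, $\|Y^2-X_2\|\le\eta$ and $\|Y^3-X_3\|\le2\eta$. Such a matrix exists, since $X$ is one. Let $R=X-Y$. The identities
\[
X^2R=(X^3-Y^3)+(Y^2-X^2)Y,\qquad Y^2R=(X^3-Y^3)+(Y^2-X^2)X
\]
show that both left-hand sides have norm at most $6\eta$. Therefore $\|XR\|^2=\|RX^2R\|\le12\eta$, and likewise $\|YR\|^2\le12\eta$. It follows that $\|R\|^2=\|XR-YR\|\le7\sqrt\eta\le\eps^2$. Take $\hat A=dY$.
\end{proof}

\begin{lemma}\label{lem:decomp}
With $\tO(N/d)$ probes one can w.o.p.\ find a partition of the vertices of $H$ such that at least $Nd/(2L)$ edges lie inside parts, and every part $P$ satisfies
\begin{equation}\label{eq:expand}
e_H(S,P\setminus S)\ge\beta d\min\{|S|,|P\setminus S|\}\qquad\text{for all }S\subseteq P.
\end{equation}
\end{lemma}

\begin{proof}
For a partition $\mcP$, let $\cut(\mcP)$ be the number of edges of $H$ between different parts, and let $\Phi(\mcP)=\sum_{P\in\mcP}|P|\log(N/|P|)\le N\log N$. Suppose that $\mcQ$ refines $\mcP$, and write $P_S$ for the part of $\mcP$ that contains $S\in\mcQ$. Since $x\log(1/x)\ge\min\{x,1-x\}$ on $(0,1]$,
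\begin{equation}\label{eq:entropy}
\Phi(\mcQ)-\Phi(\mcP)=\sum_{S\in\mcQ}|S|\log\frac{|P_S|}{|S|}\ge\sum_{S\in\mcQ}\min\{|S|,|P_S\setminus S|\}.
\end{equation}

Let $\mcP_0$ have a single part. In round $j=1,\dots,L$, apply Lemma~\ref{lem:learn} to $\mcP_{j-1}$. For $S\subseteq P\in\mcP_{j-1}$ we have $e_H(S,P\setminus S)=\sum_{v\in S}\deg_{H'}(v)-\one_S^{\top}A\one_S$. Using the smaller of $S$ and $P\setminus S$ in this formula, we know the left-hand side within $2\eps d\min\{|S|,|P\setminus S|\}$. Each newly cut edge leaves two parts of a refinement. So by~\eqref{eq:entropy}, for every refinement $\mcQ$ of $\mcP_{j-1}$ we obtain an estimate $\kappa_j(\mcQ)$ of $(\cut(\mcQ)-\cut(\mcP_{j-1}))/d$ with error at most $\eps(\Phi(\mcQ)-\Phi(\mcP_{j-1}))$. Let $\beta_j=2\beta-6\eps j$, and let $\mcP_j$ be a refinement that minimizes
\[
\kappa_j(\mcQ)-\beta_j\bigl(\Phi(\mcQ)-\Phi(\mcP_{j-1})\bigr).
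\]

Write $x_j=\Phi(\mcP_j)-\Phi(\mcP_{j-1})$ and $y_j=(\cut(\mcP_j)-\cut(\mcP_{j-1}))/d$. Both $\mcP_{j-1}$ and $\mcP_{j+1}$ were candidates in round $j$. Comparing $\mcP_j$ with them gives, respectively,
\[
y_j\le(\beta_j+\eps)x_j\qquad\text{and}\qquad y_{j+1}\ge(\beta_j-\eps)x_{j+1}-2\eps x_j .
\]
Summing the first inequality gives $\cut(\mcP_L)\le2\beta dN\log N\le Nd/(2L)$, which proves the claim about the edges.

The first inequality for $j+1$ reads $y_{j+1}\le(\beta_j-5\eps)x_{j+1}$. Together with the second, it gives $x_{j+1}\le x_j/2$. Hence $x_L<1$, and by~\eqref{eq:entropy} this means that $\mcP_L=\mcP_{L-1}$. So no refinement had a negative objective value in round $L$. Applying this to the refinement that splits one part $P$ into $S$ and $P\setminus S$, we get
\[
e_H(S,P\setminus S)\ge(\beta_L-\eps)d\min\{|S|,|P\setminus S|\}.
\]
Since $\beta_L-\eps\ge\beta$, the partition $\mcP_L$ is as required.
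\end{proof}

\subsection{Blocks with Perfect Matchings}

\begin{lemma}\label{lem:blocks}
With $\tO(N/d)$ probes one can w.o.p.\ find disjoint blocks of size $\tO(N/d)$ that cover at least $N/(4L)$ vertices of $H$, such that each block induces a subgraph of $H$ with a perfect matching.
\end{lemma}

\begin{proof}
Take the partition of Lemma~\ref{lem:decomp}, and estimate the degrees inside the parts by Lemma~\ref{lem:learn}. No further probes are made. Consider a part $P$ with more than one vertex. Let $m$ be the number of edges of $H[P]$, and let $d_v$ be the degrees in this graph. By~\eqref{eq:expand}, $\beta d\le d_v\le d$, and hence $m\ge(\beta d)^2$. The estimates satisfy $\hat d_v=(1\pm\xi)d_v$, where $\xi=\eps/\beta=L^{-5}$.

\smallskip\noindent\textbf{The construction.}
Let $k=\lfloor d/L^{30}\rfloor$ and $p_v=\hat d_v/(2dk)$. Then $kp_v\le1$ and $p_v\ge L^{28}/(4d)$. Independently, each $v\in P$ joins at most one of $k$ groups, choosing each group with probability $p_v$. In every group, delete a uniformly random subset of the larger side so that the sides become equal. What remains of the group is a block.

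Let $\mu=m/(2dk)\ge L^{26}/2$. The degrees on each side of $H[P]$ sum to $m$, so w.o.p.\ each side of each group has $(1\pm2\xi)\mu$ vertices. Thus only an $O(\xi)$ fraction of the larger side is deleted, and a block has $O(\mu)=\tO(N/d)$ vertices. The blocks in $P$ cover at least $k\mu=m/(2d)$ vertices. Summing over the parts gives at least $N/(4L)$.

It remains to show that w.o.p.\ a given block has a perfect matching. Let $r=(1\pm2\xi)\mu$ be the size of each of its sides. Let $C$ be the matrix, with rows and columns indexed by the two sides of $P$, in which $C_{uv}=1/\sqrt{d_ud_v}$ if $uv$ is an edge and $C_{uv}=0$ otherwise. Let $Q$ be the $r\times r$ matrix with entries $C_{uv}/\sqrt{p_up_v}$, for $u$ and $v$ in the block.

\smallskip\noindent\textbf{Row and column sums.}
Fix $u\in P$. The sum of $C_{uv}/\sqrt{p_up_v}$ over the vertices $v$ of the group has mean
\[
\sum_{v:\,C_{uv}>0}\sqrt{\frac{p_v}{d_vd_up_u}}=1\pm O(\xi),
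\]
and its terms are at most $4L^{-26}$. By the Chernoff bound it is $1\pm O(\xi)$ w.o.p. By the Chernoff bound for sampling without replacement, the deletion decreases it by $O(\xi)$. The same holds for the other side. So all row and column sums of $Q$ are $1\pm O(\xi)$.

\smallskip\noindent\textbf{The spectral gap.}
The top singular value of $C$ is $1$, with singular vectors $x_u=\sqrt{d_u/m}$ and $y_v=\sqrt{d_v/m}$. Let $M=C-xy^{\top}$. By~\eqref{eq:expand}, $H[P]$ has conductance at least $\beta$. Cheeger's inequality~\cite{Chu97} then bounds the second eigenvalue of its normalized adjacency matrix by $1-\beta^2/2$. As the graph is bipartite, this says that $\|M\|\le1-\beta^2/2$.

Since $M=(I-xx^{\top})C=C(I-yy^{\top})$, the rows and columns of $M$ are no longer than those of $C$. Their squared norms are therefore at most $L^2/d$. Also $|M_{uv}|\le\max\{L^2/d,d/m\}\le L^4/d$.

First keep the columns $v$ of $M$ that belong to the group, and divide each by $\sqrt{p_v}$. By Lemma~\ref{lem:matrix}, the squared norm of the matrix increases by at most $\xi$. The squared norm of a row is now a sum of independent terms, each at most $4L^{-20}/d$, with total mean at most $L^2/d$. W.o.p.\ it is at most $2L^2/d$. We may therefore apply Lemma~\ref{lem:matrix} to the rows in the same way, and the squared norm again increases by at most $\xi$. Passing from the group to the block does not increase the norm.

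The resulting matrix has entries $Q_{uv}-x_uy_v/\sqrt{p_up_v}$, and $x_uy_v/\sqrt{p_up_v}=(1\pm O(\xi))/r$. Hence
\begin{equation}\label{eq:gap}
\|Q-\one\one^{\top}/r\|\le1-\beta^2/2+O(\xi).
\end{equation}

\smallskip\noindent\textbf{Hall's condition.}
Suppose that the block has no perfect matching. By K\H{o}nig's theorem there are nonempty sets on opposite sides, of total size $r+1$, with no edges between them. Let $S$ be the smaller one; by symmetry, assume that it is a set of rows. Then all neighbors of $S$ in the block lie in a set $T$ of columns with $|T|=|S|$, and $s=|S|/r\le2/3$.

The vectors $z=\one_S-s\one$ and $z'=\one_T-s\one$ are orthogonal to $\one$, and $\|z\|\,\|z'\|=(1-s)|S|$. Because $\one_S^{\top}Q\one_T=\one_S^{\top}Q\one$, the row and column sums give
\[
z^{\top}Qz'=\bigl(1-s-s+s\pm O(\xi)\bigr)|S|=\bigl(1\pm O(\xi)\bigr)\|z\|\,\|z'\|.
\]
This contradicts~\eqref{eq:gap}, since $\xi=o(\beta^2)$.
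\end{proof}

\subsection{Reducing the Degree}

We now return to arbitrary graphs. The next lemma extracts a graph satisfying~\eqref{eq:star} from the edges at the high degree vertices.

\begin{lemma}\label{lem:round}
Let $A\subseteq W\subseteq V$ be known sets, and let $L^{100}\le\Delta\le n$. Suppose that $G[W]$ has maximum degree at most $2\Delta$, that every vertex of $A$ has degree at least $\Delta/2$ in $G[W]$, and that $a=|A|\ge L^{62}n/\Delta$. With $\tO(n/\Delta)$ probes one can w.o.p.\ find disjoint blocks in $W$, each of size $\tO(n/\Delta)$ and with a perfect matching, that cover at least $a/(24L)$ vertices of $A$.
\end{lemma}

\begin{proof}
Let $A'$ contain each vertex of $A$ independently with probability $1/2$. W.o.p.\ $|A'|\ge a/3$, and every vertex of $A$ has at least $\Delta/5$ neighbors in $W\setminus A'$. For $v\in W\setminus A'$ let $\delta_v=|N(v)\cap A'|$. Then $a\Delta/15\le\sum_v\delta_v\le2a\Delta$.

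Let $d_0=a\Delta/(60n)\ge L^{60}$. With $\tO(a/d_0)=\tO(n/\Delta)$ probes, obtain estimates $\hat\delta_v$ with error at most $\max\{d_0,\delta_v\}/4$. The vertices with $\hat\delta_v<d_0$ contribute at most $2d_0n=a\Delta/30$ to $\sum_v\delta_v$. Split the other vertices into $O(\log n)$ classes, one for each $d=3\cdot2^jd_0$ with $j\ge0$, by the condition $d/3\le\hat\delta_v<2d/3$. In the class of $d$ we have $d/4\le\delta_v\le d$. Choose the class $B$ that maximizes $d|B|$. Then
\[
\Omega(a\Delta/\log n)\le d|B|\le8a\Delta\qquad\text{and}\qquad d\le8\Delta .
\]

Let $B'$ contain each vertex of $B$ independently with probability $d/(8\Delta)$. W.o.p.\ $\Omega(a/\log n)\le|B'|\le2a$, and every vertex of $A'$ has at most $d$ neighbors in $B'$. Let $H$ be the bipartite graph between $A'$ and $B'$. It has $N\in[a/3,3a]$ vertices, maximum degree at most $d$, and at least $|B'|d/4\ge Nd/L$ edges. So~\eqref{eq:star} holds, and $N/d\le a/d_0=60n/\Delta$. Apply Lemma~\ref{lem:blocks}. Half of each block lies in $A'$, so at least $N/(8L)\ge a/(24L)$ vertices of $A$ are covered.
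\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
Let $W$ denote the set of vertices that are not yet in a block. We run one phase for each $\Delta=2^iD<n$ with $i\ge0$, in decreasing order. The phase reduces the maximum degree of $G[W]$ from at most $2\Delta$ to at most $\Delta$. It sets $A=W$ and repeats the following steps.
\begin{enumerate}
\item Estimate all degrees in $G[W]$ within $\Delta/4$. Remove from $A$ the vertices whose estimate is less than $3\Delta/4$.
\item If $|A|<L^{62}n/\Delta$, probe all of $A$ and choose a maximal matching among the edges of $G[W]$ that meet $A$. Make each of its edges a block, remove these blocks from $W$, and end the phase.
\item Otherwise apply Lemma~\ref{lem:round}, and remove the new blocks from $A$ and from $W$.
\end{enumerate}
A vertex removed in Step~1 has degree at most $\Delta$ from then on, and a vertex that stays has degree at least $\Delta/2$, as Lemma~\ref{lem:round} requires. After Step~2, every vertex of $A$ is in a block or is isolated in $G[W]$. So the phase achieves its goal. Step~3 shrinks $A$ by a factor of $1-1/(24L)$ or better, so there are at most $L^2$ iterations. Each of them makes $\tO(n/\Delta)$ probes.
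\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
On every query, run the procedure of Theorem~\ref{thm:reduce} with $D=\lceil n^{1/3}\rceil$ and the same part of the seed. All queries thus find the same blocks, and the same set $W$ of remaining vertices. If the queried vertex is in a block, probe the whole block and answer according to its lexicographically first perfect matching. Otherwise run the LCA of Theorem~\ref{thm:bounded}, with an independent seed, on the graph on $V$ formed by the edges of $G[W]$. As $W$ is known, a probe to this graph costs one probe to $G$.

The resulting matching covers $V\setminus W$ and is maximal in $G[W]$, so it is maximal in $G$. The number of probes is $\tO(n/D+D^2)=\tO(n^{2/3})$.
\end{proof}

\subsection{Zero-Error LCAs}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
For edge queries, the lower bound is Theorem~\ref{thm:lower}. For the upper bound, stop the LCA of Theorem~\ref{thm:upper} at its probe bound. Let $M_0$ consist of the edges $uv$ for which it answers $u$ on query $v$, and $v$ on query $u$. This is always a matching. Given an edge, find the partners of its endpoints in $M_0$, which takes $\tO(n^{2/3})$ probes. If either endpoint has a partner, answer according to $M_0$. Otherwise read the whole graph, and answer according to the greedy extension of $M_0$ in lexicographic order. The answers always describe this extension, and the whole graph is read only if the original LCA fails.

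For vertex queries, $n$ probes suffice. For the lower bound, take a clique on $k$ vertices, where $k\in\{n-1,n\}$ is odd, and add an isolated vertex if needed. Fix any seed. Some vertex $v$ of the clique is reported to be unmatched. Let $Q$ consist of $v$ and the vertices probed on this query, and delete all edges with no endpoint in $Q$. The LCA sees no difference, so it still reports that $v$ is unmatched. Since it never errs, the $k-1$ neighbors of $v$ are all matched in the new graph, by edges that meet $Q\setminus\{v\}$. Hence at least $(k-1)/2$ probes were made.
\end{proof}

\subsection{Discussion}

We have not tried to optimize the powers of $\log n$, and the procedure of Theorem~\ref{thm:reduce} uses exhaustive search, so it is efficient only in its probes. The proof of Theorem~\ref{thm:lower} works with the expected size of the output, and for this reason it needs a polynomially small failure probability ($D^{-2}$ suffices). We do not know whether the same lower bound holds for LCAs that may err with constant probability.

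\section{Upper Bound for Vertex Cover}\label{sec:VC}

A vertex cover may include the few vertices on which the greedy recursion is slow. This lets us use an average-case bound in place of Theorem~\ref{thm:bounded}.

\begin{proof}[Proof of Theorem~\ref{thm:VC}]
Apply Theorem~\ref{thm:reduce} with $D=\sqrt{\alpha n}$. Let $X$ be the union of the blocks, and let $W=V\setminus X$. Let $d=\lceil\sqrt{n/\alpha}\rceil$. Call a vertex of $W$ \emph{heavy} if its degree in $G[W]$ exceeds $d$, and \emph{light} otherwise. Form $G^*$ from $G[W]$ by splitting each heavy vertex of degree $g$ into $\lceil g/d\rceil$ copies, each of which takes at most $d$ consecutive edges of its list. The seed orders the edges by their names in $G$. Each call of the procedure of Theorem~\ref{thm:behnezhad} on $G^*$ then costs one probe to $G$, because probing the far endpoint of an edge reveals which copy owns the edge.

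The cover consists of the non-isolated vertices of $X$, the heavy vertices, and the light vertices for which the procedure either reports ``covered'' or exceeds $dL$ calls. This takes $\tO(n/D+d)=\tO(\sqrt{n/\alpha})$ probes. The result is always a vertex cover, since an edge between light vertices is an edge of $G^*$.

Let $\nu$, $\nu_X$ and $\nu_W$ be the sizes of minimum vertex covers of $G$, $G[X]$ and $G[W]$, so that $\nu_X+\nu_W\le\nu$. If $\nu=0$ the output is empty. Otherwise a failure of Theorem~\ref{thm:reduce} adds $o(1)$ to the expected ratio, so assume that it succeeds. Then $G[X]$ has a perfect matching, and $|X|\le2\nu_X$. The graph $G[W]$ has $m\le D\nu_W\le\alpha d\nu_W$ edges. The heavy vertices have at most $4m/d\le4\alpha\nu_W$ copies in total. Thus $G^*$ has a vertex cover of size at most $(1+4\alpha)\nu_W$, and any matching in $G^*$ covers at most twice that many vertices. By Theorem~\ref{thm:behnezhad} and Markov's inequality, the expected number of vertices that exceed $dL$ calls is $O(m\log n/(dL))=o(\alpha)\nu_W$. The expected size of the cover is therefore $O(\alpha)\nu$.

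If $\alpha=1$ then $d\ge D$, and there are no heavy vertices. The expected size is then at most $2\nu_X+(2+o(1))\nu_W$.
\end{proof}

\appendix

\section{Two Concentration Bounds}\label{app:conc}

\begin{proof}[Proof of Lemma~\ref{lem:chernoff}]
Fix a power of two $b'$, and define $J$ and $\bar J$ using the truncated weights $\min\{w_e,b'\}$. Each available edge is matched at rate $1$, and $e^y-1\le y+y^2$ for $|y|\le1$. Hence, for either choice of sign,
\[
\exp\Bigl(\frac{\eta}{b'}\bigl(\pm(J(t)-\bar J(t))-\eta\bar J(t)\bigr)\Bigr)
\]
is a nonnegative supermartingale with initial value $1$. It reaches $e^L$ with probability at most $e^{-L}$. So with probability at least $1-2e^{-L}$, we have $|J(t)-\bar J(t)|\le\eta\bar J(t)+b'L/\eta$ for all $t$.

Take a union bound over the $O(\log n)$ powers of two in $[n^{-10},2n^{10}]$. Given $t$ and $b$ as in the lemma, use $b'\in[b,2b)$. The truncation then has no effect up to time $t$.
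\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:matrix}]
The matrix Bernstein inequality~\cite[Theorem~6.1.1]{Tro15} states the following. If $X_v$ are independent symmetric $r\times r$ matrices with mean zero, $\|X_v\|\le b$ and $\|\sum_v\E X_v^2\|\le\nu$, then
\[
\Pr\Bigl[\Bigl\|\sum_vX_v\Bigr\|\ge\eta\Bigr]\le2r\exp\Bigl(-\frac{\eta^2}{2\nu+2b\eta/3}\Bigr).
\]
Take $X_v=(\one[v\text{ kept}]/p_v-1)M_vM_v^{\top}$ and $b=\eta^2/L$. Then $\sum_v\E X_v^2\preceq bMM^{\top}$, so we may take $\nu=16b$. The failure probability is at most $4ne^{-L/33}$.
\end{proof}

\end{document}
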